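\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Os}{\mathcal{O}_s^{\infty}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Fc}{\mathcal{F}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\title{Cross theorems for continuous foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
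\maketitle

\begin{abstract}
We prove a cross theorem in which the coordinate lines of $\R^n$ are replaced by $n$ families of analytic arcs
that depend only continuously on their base point. A function with uniformly bounded holomorphic extensions
along these arcs extends holomorphically, with the same bound, to a fixed complex neighborhood. For
perturbations of the straight cross we find the optimal tube of extension. In particular, Journ\'e's regularity
lemma holds in the real analytic category for continuous foliations of any dimension and codimension, with no
assumption on the holonomy. The cross theorem is false if the families are not continuous.
\end{abstract}

\noindent{\bf Classification AMS 2020:} Primary 32D15; Secondary 32U05, 26E05, 37C86

\section{Introduction}

Let $\Omega\subset\R^n$ be an open set and let $E$ be the open unit disc of $\C$. A {\it field of arcs} on
$\Omega$ is a continuous mapping $\gamma:\Omega\times E\to\C^n$ such that, for every $x\in\Omega$, the mapping
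$\gamma(x,\cdot)$ is holomorphic, sends $(-1,1)$ into $\R^n$, and satisfies $\gamma(x,0)=x$. The straight fields
$x+te_1,\dots,x+te_n$, where $(e_j)$ is the standard basis, sweep out an $n$-fold cross in the usual sense.

\smallskip

This article is devoted to the following PROBLEM:

\medskip

{\it Let $\gamma_1,\dots,\gamma_n$ be fields of arcs on $\Omega$ whose tangent vectors are linearly independent
at every point. Let $f:\Omega\to\C$ be such that all the functions $t\mapsto f(\gamma_j(x,t))$ extend
holomorphically to $E$, with a common bound. Is $f$ real analytic? If so, to which open subset of $\C^n$ does it
extend?}

\medskip

Here is what was known.

For straight fields the answer goes back to Bernstein \cite{Be}. His theorem was the first cross theorem, and the
work of Siciak \cite{Si} and Zahariuta \cite{Za} grew out of it. The theory now allows arbitrary manifolds,
boundary crosses and singularities, as in the article of Nguy\^en and Pflug \cite{NP} which is our starting
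point; see also \cite{JP2}. These results rest on the product structure of the cross.

Smooth curved families can be treated by CR geometry, through the edge-of-the-wedge theorem of Airapetyan and
Henkin \cite{AH} or the FBI transform \cite{BCT}. Chirka \cite{Ch} has studied the parallel question for Hartogs'
theorem and foliations by complex curves.

Families that are only continuous arise in dynamics, where invariant foliations have regular leaves but
irregular holonomy. Journ\'e \cite{Jo} proved that a function which is uniformly $\mathcal C^\infty$ along two
transverse continuous foliations with uniformly smooth leaves is $\mathcal C^\infty$. This lemma has become a
basic tool of rigidity theory. De la Llave \cite{Ll} obtained an analytic counterpart for the stable and unstable
foliations of analytic Anosov systems. His method uses the absolute continuity of these foliations and the
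regularity of their Jacobians. Absolute continuity can fail even if the leaves are analytic \cite{Mi}, and some
applications of Journ\'e's lemma depend on not having to assume it (see \cite{Go}). To our knowledge, the
analytic statement for general continuous foliations, or even H\"older ones, has remained open.

\smallskip

We answer the PROBLEM affirmatively and deduce the analytic Journ\'e lemma. The difficulty is that the
complexified arcs may cross one another and may sweep out a non-rectifiable set, on which there is no Stokes
formula. Nor is it enough that the arcs be nearly straight: Example \ref{ex_discontinuous} shows that continuity
in $x$ must be used.

The proof has two parts. A count of dimensions shows that the graph of $f$ over the complexified arcs is {\it
pluripolar}. We then prove that {\it a continuous function is real analytic if its graph can be pushed
continuously, inside a pluripolar set, in enough imaginary directions} (Theorem \ref{thm_deformation}). Large
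powers of a polynomial which is small on the pluripolar set absorb the uncontrolled areas in Stokes' formula.

Several ingredients are borrowed. Counting arguments were used to prove pluripolarity of graphs by Coman,
Levenberg and Poletsky \cite{CLP}. That pluripolarity and continuity together force analyticity was discovered by
Shcherbina \cite{Sh} for graphs over complex domains, although we use neither his theorem nor his proof. The
kernel in Lemma \ref{lem_kernel} comes from the FBI inversion formula (see \cite[Section 9.6]{Ho1}), and the
primitive (\ref{eq_G}) is the one in Hermite's proof of the transcendence of $e$.

\section{Preliminaries and the main result}

For $z,w\in\C^n$ put $z\cdot w:=\sum z_jw_j$, $z^2:=z\cdot z$ and $\|z\|_1:=\sum|z_j|$, and let $|z|$ be the
Euclidean norm. We write $\B(a,r)$ for a closed ball of $\R^n$, $\Delta$ for the closed unit polydisc in any
dimension, and $\|\cdot\|_K$ for the supremum norm on $K$. Finally,
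$d(x):=\dist(x,\R^n\setminus\Omega)\in(0,\infty]$ for $x\in\Omega$.

\subsection{Pluripolar sets}

A set in $\C^p$ is {\it pluripolar} if it lies in $\{\psi=-\infty\}$ for some plurisubharmonic function
$\psi\not\equiv-\infty$ on $\C^p$. We shall use the following classical facts.

\begin{itemize}
\item[(P1)] Locally pluripolar sets are pluripolar (Josefson). Nonempty open subsets of $\R^p$ are not
pluripolar in $\C^p$. See \cite{Kl}.
\item[(P2)] A compact set $K\subset\C^p$ is non-pluripolar if and only if there is $c>0$ such that
$\|P\|_\Delta\le e^{cD}\|P\|_K$ for all $D\geq1$ and all polynomials $P$ of degree at most $D$ (Siciak; see
\cite[Chapter 5]{Kl}).
\item[(P3)] Let $(v_m)$ be plurisubharmonic functions on a domain, locally uniformly bounded above and not
tending to $-\infty$ locally uniformly. Then along a subsequence the upper regularization $v$ of $\limsup v_m$ is
plurisubharmonic and $v\not\equiv-\infty$ \cite[Section 3.2]{Ho2}. Moreover, $v=\limsup v_m$ outside a
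pluripolar set \cite{BT}.
\item[(P4)] If $U$ is a ball, $0<R\le\infty$ on $U$, and $\{(z,t)\in U\times\C:\ |t|<R(z)\}$ is a pseudoconvex
domain, then $-\log R$ is plurisubharmonic or identically $-\infty$ (Hartogs; see \cite{JP1}).
\end{itemize}
Recall also that $|P(z)|\le\max(1,|z_1|,\dots,|z_p|)^D\|P\|_\Delta$ if $\deg P\le D$.

\subsection{Curved crosses and separate holomorphy}

\begin{definition}
A {\it curved cross} over $\Omega$ is an $n$-tuple $\Gamma=(\gamma_1,\dots,\gamma_n)$ of fields of arcs on
$\Omega$ such that $\partial_t\gamma_1(x,0),\dots,\partial_t\gamma_n(x,0)$ are linearly independent for every
$x\in\Omega$. For $0\le\eta<1/\sqrt n$ we call it an {\it $\eta$-cross} if
\begin{equation}\label{eq_eta}
|\gamma_j(x,t)-x-te_j|\le\eta|t|,\qquad (x,t)\in\Omega\times E,\quad j=1,\dots,n.
\end{equation}
\end{definition}

By the Schwarz lemma, (\ref{eq_eta}) only says that $\Gamma$ is uniformly $\eta$-close to the straight cross. It
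implies $|\gamma_j(x,t)-x|\le2|t|$. The arcs of a field are not required to form a foliation.

\begin{definition}
We write $f\in\Os(\Gamma)$ if $f:\Omega\to\C$ is a function for which there are bounded functions
$F_1,\dots,F_n$ on $\Omega\times E$, holomorphic in the second variable, such that
$$F_j(x,t)=f(\gamma_j(x,t))$$
whenever $t$ is real and $\gamma_j(x,st)\in\Omega$ for all $s\in[0,1]$. The $F_j$ are determined by $f$, and we
put $\|f\|_\Gamma:=\max_j\sup|F_j|$.
\end{definition}

No continuity or measurability of $f$ is assumed. Nor do we assume that the $F_j$ agree at non-real points where
two complexified arcs meet.

\subsection{Statement of the main result}

\begin{maintheorem}
Let $\Gamma$ be a curved cross over an open set $\Omega\subset\R^n$.
\begin{itemize}
\item[1)] There is an open neighborhood $\widehat\Omega$ of $\Omega$ in $\C^n$, depending only on $\Gamma$, such
that every $f\in\Os(\Gamma)$ extends to a function $\hat f\in\Oc(\widehat\Omega)$ with
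$|\hat f|\le\|f\|_\Gamma$. In particular, $f$ is real analytic.
\item[2)] Suppose that $\Gamma$ is an $\eta$-cross, and put
$$\widehat W:=\Big\{x+iy\in\Omega+i\R^n:\ \|y\|_1<1-\sqrt n\,\Big(\eta+\frac{100}{d(x)^2}\Big)\Big\}.$$
Then for every $f\in\Os(\Gamma)$ there is a unique $\hat f\in\Oc(\widehat W)$ with $\hat f=f$ on
$\widehat W\cap\R^n$, and $|\hat f|\le\|f\|_\Gamma$.
\end{itemize}
\end{maintheorem}

Observe that $\widehat W$ does not depend on any modulus of continuity. For $\Omega=\R^n$ it is the tube
$\{\|\Im z\|_1<1-\eta\sqrt n\}$, which for $\eta=0$ is the envelope of the straight cross. Example
\ref{ex_sharp} shows that this tube and the condition $\eta<1/\sqrt n$ are both optimal.

As in the theorems of Bernstein and Journ\'e, the hypothesis includes a uniform bound. Siciak \cite{Si} removed
it for straight crosses. We do not know whether it can be removed for a pair of continuous foliations.

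\section{Auxiliary results}

Up to and including Proposition \ref{prop_pluripolar}, $\Gamma$ is an $\eta$-cross and
$b:=2\sqrt n/(1-\eta\sqrt n)$.

\begin{lemma}\label{lem_chain}
Let $x\in\Omega$ and $x'\in\R^n$ satisfy $b|x'-x|<\min(1,d(x))$. Then there is $t\in\R^n$ with
$\|t\|_1\le\frac b2|x'-x|$ such that the chain $x^0:=x$, $x^j:=\gamma_j(x^{j-1},t_j)$ ends at $x^n=x'$. The real
arcs joining these points lie in $\B(x,b|x'-x|)$.
\end{lemma}

\begin{proof}
Put $r:=|x'-x|/(1-\eta\sqrt n)$. If $|t|\le r$, then $\|t\|_1\le\frac b2|x'-x|<\frac12$. So the chain is well
defined, and its arcs stay within distance $2\|t\|_1$ of $x$. Its end point $X(t)$ depends continuously on $t$,
and $|X(t)-x-t|\le\eta\sqrt n\,r$ by (\ref{eq_eta}). Hence
$$t\longmapsto (x'-x)-(X(t)-x-t)$$
maps $\B(0,r)$ into itself. By Brouwer's theorem it has a fixed point, and there $X(t)=x'$.
\end{proof}

\begin{lemma}\label{lem_continuous}
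If $f\in\Os(\Gamma)$, then $f$ and $F_1,\dots,F_n$ are continuous.
\end{lemma}

\begin{proof}
The Schwarz lemma gives $|F_j(x,t)-f(x)|\le2\|f\|_\Gamma|t|$. By Lemma \ref{lem_chain}, $f$ is locally
Lipschitz. If $x_k\to x$, it follows that $F_j(x_k,t)\to F_j(x,t)$ for all small real $t$. By Vitali's theorem
the convergence is locally uniform on $E$.
\end{proof}

The next lemma says that $O(L^n)$ zeros are enough to make a function of $\Os(\Gamma)$ exponentially small in
$L$.

\begin{lemma}\label{lem_sampling}
Suppose that $\B(0,4r)\subset\Omega$, where $0<r\le\frac1{10}$, and let $L\ge1/r$. Let $f\in\Os(\Gamma)$ with
$\|f\|_\Gamma\le1$. If every point of $\B(0,r)$ is within distance $1/(4bL)$ of a zero of $f$, then
$|f|\le e^{-3Lr^2/4}$ on $\B(0,r/2)$.
\end{lemma}

\begin{proof}
Put $h(x):=f(x)e^{-Lx^2}$, and let $\mu=|h(x^*)|$ be the maximum of $|h|$ on $\B(0,4r)$. It suffices to show that
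$\mu\le e^{-Lr^2}$. Suppose not. Then $|x^*|<r$, since $|f|\le1$.

Fix $j$ and $x\in\B(0,2r)$, and consider
$$\chi(t):=F_j(x,t)\exp\big(-L\gamma_j(x,t)^2\big),\qquad |t|\le r.$$
For real $t$ we have $\chi(t)=h(\gamma_j(x,t))$, so $|\chi(t)|\le\mu$. For complex $t$ we have
$|\Im\gamma_j(x,t)|\le2r$, so $|\chi(t)|\le e^{4Lr^2}\le\mu e^{5Lr^2}$. In each of the two half-discs, the
harmonic measure of the semicircle at the point $t$ equals
$\frac2\pi\big|\arg\frac{r+t}{r-t}\big|\le2|t|/r$. The two-constants theorem therefore gives
$$|\chi(t)|\le\mu e^{10rL|t|}\le\mu e^{L|t|}.$$
By the Schwarz lemma on the disc of radius $1/L$,
\begin{equation}\label{eq_bernstein}
|h(\gamma_j(x,t))-h(x)|\le4\mu L|t|,\qquad x\in\B(0,2r),\quad -1/L\le t\le 1/L.
\end{equation}
Let $x'$ be a zero of $f$ with $|x'-x^*|\le1/(4bL)$. Lemma \ref{lem_chain} joins $x^*$ to $x'$ by a chain in
$\B(0,2r)$ with $\|t\|_1\le1/(8L)$. Summing (\ref{eq_bernstein}) along this chain, we get
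$\mu=|h(x^*)-h(x')|\le\mu/2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop_pluripolar}
For every $f\in\Os(\Gamma)$ the set
$$\big\{(\gamma_j(x,t),F_j(x,t)):\ x\in\Omega,\ t\in E,\ 1\le j\le n\big\}$$
is pluripolar in $\C^{n+1}$.
\end{proposition}

\begin{proof}
We first show that the graph of $f$ over $\Omega$ is pluripolar. By (P1) this is a local question. After
translating, shrinking $\Omega$ and dividing $f$ by a constant, we may assume that
$\B(0,4r)\subset\Omega\subset\B(0,1)$, $r\le\frac1{10}$ and $\|f\|_\Gamma\le1$. It is enough to treat the graph
$K$ of $f$ over $\B(0,r/2)$, which is compact.

For large $L$ choose a $1/(4bL)$-dense subset of $\B(0,r)$ with $O(L^n)$ points. The polynomials of degree at most
$D$ on $\C^{n+1}$ form a space of dimension greater than $D^{n+1}/(n+1)!$. So there are an integer
$1\le D=O(L^{n/(n+1)})$ and a polynomial $P$ of degree at most $D$, with $\|P\|_\Delta=1$, such that
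$g(x):=P(x,f(x))$ vanishes on this subset. The functions $P(\gamma_j,F_j)$ show that $g\in\Os(\Gamma)$ and
$\|g\|_\Gamma\le3^D$. By Lemma \ref{lem_sampling},
$$\|P\|_K\le3^De^{-3Lr^2/4}.$$
Since $L/D\to\infty$ as $L\to\infty$, the set $K$ is pluripolar by (P2).

Now let $\psi\not\equiv-\infty$ be plurisubharmonic on $\C^{n+1}$ and equal to $-\infty$ on the whole graph of
$f$. The subharmonic function $t\mapsto\psi(\gamma_j(x,t),F_j(x,t))$ equals $-\infty$ on a real interval, and
therefore on all of $E$.
\end{proof}

We next introduce the kernel. Fix $\kappa>0$. For $w\in\C^n$ and a unit vector $\omega\in\R^n$ put
\begin{equation}\label{eq_phi}
\varphi_\omega(w):=\Re(i\omega\cdot w-\kappa w^2)=-\omega\cdot\Im w+\kappa|\Im w|^2-\kappa|\Re w|^2 .
\end{equation}
For $\xi=|\xi|\omega\in\R^n\setminus\{0\}$ and $\lambda>0$ put
\begin{align*}
k_\xi(w)&:=(2\pi)^{-n}(1+i\kappa\,\omega\cdot w)\exp\big(i\xi\cdot w-\kappa|\xi|w^2\big),\\
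K_\lambda(w)&:=(2\pi)^{-n}e^{-\kappa\lambda w^2}\int_{|\xi|\le\lambda}e^{i\xi\cdot w}\,d\xi .
\end{align*}

\begin{lemma}\label{lem_kernel}
\begin{itemize}
\item[(i)] $K_\lambda(w)=\int_{|\xi|\le\lambda}k_\xi(w)\,d\xi$ for $w\in\C^n$.
\item[(ii)] $|K_\lambda(w)|\le\lambda^ne^{-\kappa\lambda|w|^2}$ for $w\in\R^n$.
\item[(iii)] If $q$ is a polynomial and $x$ is an interior point of a closed ball $B\subset\R^n$, then
$\int_Bq(x')K_\lambda(x-x')\,dx'\to q(x)$ as $\lambda\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
The divergence theorem, applied to $\nabla_\xi e^{i\xi\cdot w}$, gives
$$-w^2\int_{|\xi|\le\lambda}e^{i\xi\cdot w}d\xi=\int_{|\xi|=\lambda}i\,\omega\cdot w\,e^{i\xi\cdot w}dS(\xi).$$
Hence $\partial_\lambda K_\lambda=\int_{|\xi|=\lambda}k_\xi\,dS(\xi)$, which proves (i). Part (ii) is clear.

By (ii) we may replace $B$ by $\R^n$ in (iii). Put $h(w):=q(x-w)e^{-\kappa\lambda w^2}$ and
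$\hat h(\xi):=\int h(w)e^{i\xi\cdot w}dw$. The integral then equals $(2\pi)^{-n}\int_{|\xi|\le\lambda}\hat h$,
while $(2\pi)^{-n}\int_{\R^n}\hat h=q(x)$. For $|\xi|\ge\lambda\ge1$,
$$|\hat h(\xi)|\le C|\xi|^{\deg q}e^{-|\xi|^2/(4\kappa\lambda)}\le C|\xi|^{\deg q}e^{-|\xi|/(4\kappa)}$$
with $C$ independent of $\lambda$. So the difference tends to $0$.
\end{proof}

The last lemma recovers a holomorphic function from a plurisubharmonic one.

\begin{lemma}\label{lem_liouville}
Let $U\subset\C^n$ be a domain, $S\subset U$ a non-pluripolar set and $f:S\to\C$ a function. Let
$v\not\equiv-\infty$ be plurisubharmonic on $U\times\C$, with
$$v(z,t)\le|t|\ \text{ on } U\times\C,\qquad v(x,t)\le\Re(tf(x))\ \text{ on } S\times\C.$$
Then there is $\hat f\in\Oc(U)$ such that $|\hat f|\le1$ and $\hat f=f$ on $S$ outside a pluripolar set.
\end{lemma}

\begin{proof}
For $x\in S$ the function $v(x,t)-\Re(tf(x))$ is subharmonic in $t\in\C$ and bounded above. It is therefore
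constant, possibly $-\infty$:
\begin{equation}\label{eq_affine_S}
v(x,t)=v(x,0)+\Re(tf(x)),\qquad (x,t)\in S\times\C .
\end{equation}
If $v(\cdot,0)\equiv-\infty$, then each $v(\cdot,t)$ equals $-\infty$ on $S$, hence on $U$, which is excluded.
Thus $S_0:=\{v(\cdot,0)=-\infty\}$ is pluripolar.

The function
$$V(z,t):=\max_{\theta\in\overline E}\big(v(z,\theta t)+v(z,-\theta t)\big)$$
is upper semicontinuous, hence plurisubharmonic. It is at most $0$ on $U\times\{0\}$ and on $S\times\C$. The open
set $\{V<1\}$ therefore has the form $\{|t|<R(z)\}$, with $R>0$ on $U$ and $R=\infty$ on $S$, and it is
pseudoconvex over every ball in $U$. Since $S$ is not pluripolar and $U$ is connected, (P4) gives
$R\equiv\infty$.

So $v(z,t)+v(z,-t)$ is bounded above, and hence constant in $t$. For $z\notin S_0$ this constant is finite, and
$v(z,\cdot)$ is both subharmonic and superharmonic. Being harmonic and at most $|t|$, it is affine:
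$$v(z,t)=v(z,0)+\Re(tg(z)),\qquad |g(z)|\le1,\quad z\in U\setminus S_0 .$$
As $k\to\infty$, the plurisubharmonic functions $k^{-1}v(z,\pm kt)$ converge in $L^1_{\rm loc}$ to
$\pm\Re(tg(z))$. Thus $\Re(tg(z))$ is pluriharmonic as a distribution. Applying
$\partial_t\partial_{\bar z_j}$ we get $\partial_{\bar z_j}g=0$ for all $j$. So $g$ agrees almost everywhere with
some $\hat f\in\Oc(U)$, and $|\hat f|\le1$. The plurisubharmonic functions $v$ and $v(z,0)+\Re(t\hat f(z))$ agree
almost everywhere, hence everywhere. By (\ref{eq_affine_S}), $\hat f=f$ on $S\setminus S_0$.
\end{proof}

\section{Using deformations in pluripolar sets}

Let $B\subset\R^n$ be a closed ball with interior $B^{\rm o}$, and let $f:B\to\C$ be continuous. A {\it
deformation of the graph of $f$} is a continuous mapping
$$H=(Z,F):B\times[0,1]\longrightarrow\C^n\times\C\qquad\text{with}\qquad H(x,0)=(x,f(x)).$$
Its {\it rim} is the set $\Sigma(H):=Z\big((B\times\{1\})\cup(\partial B\times[0,1])\big)\subset\C^n$.

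The following theorem is the core of the article. Its hypotheses involve neither holomorphy nor
differentiability.

\begin{theorem}\label{thm_deformation}
Let $H_\nu=(Z_\nu,F_\nu)$ be finitely many deformations of the graph of $f$, with $|F_\nu|\le1$, such that the
union $\Kc$ of their images is pluripolar in $\C^{n+1}$. Let $U\subset\C^n$ be a bounded domain which meets
$B^{\rm o}$, and let $\kappa,\delta>0$. Suppose that for every unit vector $\omega\in\R^n$ there is an index
$\nu=\nu(\omega)$ such that
\begin{equation}\label{eq_rim}
\varphi_\omega(z-\zeta)\le-2\delta,\qquad z\in U,\quad\zeta\in\Sigma(H_\nu).
\end{equation}
Then there is $\hat f\in\Oc(U)$ with $|\hat f|\le1$ and $\hat f=f$ on $U\cap B^{\rm o}$.
\end{theorem}

\begin{proof}
We denote the coordinates of $\C^n\times\C$ by $(z,u)$ or $(\zeta,u)$, and the closed $\epsilon$-neighborhood of
$\Kc$ by $\Kc_\epsilon$. Fix a closed real ball $B_0\subset U\cap B^{\rm o}$.

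For each integer $m\ge1$ we shall construct a plurisubharmonic function $v_m$ on $\C^n\times\C$. The function $v$
required by Lemma \ref{lem_liouville} will be a limit of these. The constants $c,c_0$ below depend only on the
data of the theorem and on $B_0$, not on $m$ or on the choices made for a given $m$. The value of $c$ may change
from line to line.

\smallskip
\noindent{\bf Step 1.} {\it Stokes' formula and the choice of a polynomial.}

By (P2) there are $D\ge1$ and a polynomial $P$ on $\C^{n+1}$, of degree at most $D$, with $\|P\|_\Delta=1$ and
$\|P\|_\Kc<e^{-m^3D}$. Choose $0<\epsilon\le1/m$ so small that $\|P\|_{\Kc_\epsilon}\le e^{-m^3D}$, and that
$\varphi_\omega(z-\zeta)\le-\delta$ for all $\omega$, all $z\in U$ and all $\zeta$ within distance $\epsilon$ of
$\Sigma(H_{\nu(\omega)})$.

Next choose a smooth function $\tilde f$ on $B$ and smooth mappings $\widetilde H_\nu$ on $B\times[0,1]$ with
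$$|\widetilde H_\nu-H_\nu|\le\epsilon,\qquad\widetilde H_\nu(x,0)=(x,\tilde f(x)).$$
To do so, take smooth $\epsilon/3$-approximations $\tilde f$ of $f$ and $H'_\nu$ of $H_\nu$, and put
$\widetilde H_\nu(x,s):=H'_\nu(x,s)-H'_\nu(x,0)+(x,\tilde f(x))$.

Let $G$ be an entire function on $\C^{n+1}$, let $z\in U$ and let $\xi=|\xi|\omega\ne0$. Writing
$d\zeta=d\zeta_1\wedge\dots\wedge d\zeta_n$, we have
$$d\big(G(\zeta,u)k_\xi(z-\zeta)\,d\zeta\big)=\partial_uG(\zeta,u)\,k_\xi(z-\zeta)\,du\wedge d\zeta .$$
Pull this back by $\widetilde H_{\nu(\omega)}$ and apply Stokes' formula on $B\times[0,1]$. The kernel is at most
$ce^{-\delta|\xi|}$ in modulus on the top and on the side of this cylinder, and at most $ce^{c|\xi|}$ inside it.
Hence
\begin{equation}\label{eq_stokes}
\Big|\int_BG(x,\tilde f(x))\,k_\xi(z-x)\,dx\Big|\le
A\Big(e^{-\delta|\xi|}\|G\|_{\Kc_\epsilon}+e^{c|\xi|}\|\partial_uG\|_{\Kc_\epsilon}\Big).
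\end{equation}
The number $A$ depends on the derivatives of the $\widetilde H_\nu$, and we have no bound for it. But it does not
depend on $G$, $z$ or $\xi$.

We now choose an integer $p\ge1$ so large that $N:=pD$ satisfies $A\le e^N$, and put $Q:=P^p$. Thus
\begin{equation}\label{eq_Q}
A\le e^N,\qquad\deg Q\le N,\qquad\|Q\|_\Delta=1,\qquad\|Q\|_{\Kc_\epsilon}\le e^{-m^3N}.
\end{equation}

\noindent{\bf Step 2.} {\it Construction of $v_m$.}

For $t\in\C$ put $\sigma:=mNt$ and
\begin{equation}\label{eq_G}
G_t(z,u):=e^{\sigma u}\sum_{l=0}^N(-1)^l\,\frac{\sigma^{N-l}}{N!}\,\partial_u^lQ(z,u).
\end{equation}
When we differentiate in $u$ the sum telescopes:
\begin{equation}\label{eq_dG}
\partial_uG_t=\frac{\sigma^{N+1}}{N!}\,e^{\sigma u}Q .
\end{equation}
On $\Kc_\epsilon$ we have $|u|\le1+1/m\le2$. Since $|\sigma|^{N+1}/N!\le e^{2|\sigma|}$, it follows that
\begin{equation}\label{eq_dG_bound}
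\|\partial_uG_t\|_{\Kc_\epsilon}\le\exp(4mN|t|-m^3N).
\end{equation}
Cauchy's inequalities give $|\partial_u^lQ|\le l!\,e^{cN}$ on $\Kc_1$. Moreover, $l!/N!\le1/(N-l)!$ and
$\sum_{k\le N}|\sigma|^k/k!\le m^Ne^{|\sigma|/m}$. Therefore
\begin{equation}\label{eq_G_bound}
|G_t(z,u)|\le\exp\big(mN\Re(tu)+N(c+\log m+|t|)\big),\qquad(z,u)\in\Kc_1 .
\end{equation}
Finally put $\lambda:=m^2N$ and
$$\Phi_m(z,t):=\int_BG_t(x,\tilde f(x))\,K_\lambda(z-x)\,dx,\qquad v_m:=\frac1{mN}\log|\Phi_m| .$$
The function $\Phi_m$ is entire on $\C^n\times\C$.

\smallskip
\noindent{\bf Step 3.} {\it Upper bounds.}

From now on $o(1)$ denotes a quantity which tends to $0$ as $m\to\infty$, uniformly for $t$ in bounded sets and
regardless of the value of $N\ge1$. For instance, $(mN)^{-1}\log\lambda=o(1)$.

Integrate (\ref{eq_stokes}) over $|\xi|\le\lambda$. By Lemma \ref{lem_kernel}(i) and (\ref{eq_Q}),
$$|\Phi_m(z,t)|\le c\lambda^ne^N\big(\|G_t\|_{\Kc_\epsilon}+e^{cm^2N}\|\partial_uG_t\|_{\Kc_\epsilon}\big),
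\qquad z\in U.$$
For bounded $t$ and large $m$, the second term in the bracket is at most $1$ by (\ref{eq_dG_bound}). The first is
at most $\exp(mN(|t|+o(1)))$ by (\ref{eq_G_bound}). Hence
\begin{equation}\label{eq_upper_complex}
v_m(z,t)\le|t|+o(1)\qquad\text{uniformly for } z\in U.
\end{equation}
At a real point $x\in B$ we use instead Lemma \ref{lem_kernel}(ii), (\ref{eq_G_bound}) and $|\tilde f-f|\le1/m$.
They give
$$v_m(x,t)\le\max_{x'\in B}\big(\Re(tf(x'))-\kappa m|x-x'|^2\big)+o(1).$$
Since $f$ is continuous,
\begin{equation}\label{eq_upper_real}
\limsup_{m\to\infty}v_m(x,t)\le\Re(tf(x)),\qquad(x,t)\in B\times\C .
\end{equation}

\noindent{\bf Step 4.} {\it A lower bound.}

Write $Q(z,u)=\sum_{l=0}^Nq_l(z)u^l$. Then $\|q_l\|_\Delta\le1$ for all $l$, and $\|q_l\|_\Delta\ge1/(N+1)$ for
some $l$. Fix such an $l$. As $B_0$ is not pluripolar, (P2) gives
\begin{equation}\label{eq_ql}
\|q_l\|_{B_0}\ge e^{-c_0N}.
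\end{equation}
By (\ref{eq_dG}), the Taylor coefficients of $t\mapsto G_t(z,u)$ of order at most $N$ do not depend on $u$. They
can therefore be read off from (\ref{eq_G}) at $u=0$. It follows that the coefficient of $t^{N-l}$ in
$\Phi_m(z,t)$ is
$$(-1)^l\,\frac{l!\,(mN)^{N-l}}{N!}\;\tilde q(z),\qquad\text{where}\quad
\tilde q(z):=\int_Bq_l(x)K_\lambda(z-x)\,dx .$$
The factor in front of $\tilde q$ has modulus at least $1$, because $N!/l!\le N^{N-l}$.

Apply (\ref{eq_stokes}) to $G(z,u)=q_l(z)$, for which $\partial_uG=0$ and $\|G\|_{\Kc_\epsilon}\le e^{cN}$. By
parts (i) and (iii) of Lemma \ref{lem_kernel},
$$\|\tilde q-q_l\|_{B_0}\le e^{cN}\int_{|\xi|>\lambda}e^{-\delta|\xi|}d\xi\le
\exp\big(cN-\tfrac12\delta m^2N\big).$$
For large $m$ this and (\ref{eq_ql}) give $\|\tilde q\|_{B_0}\ge\frac12e^{-c_0N}$. By Cauchy's inequality in $t$,
\begin{equation}\label{eq_lower}
\max_{B_0\times\overline E}v_m\ge-\frac{c_0+1}{m}\qquad\text{for large } m.
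\end{equation}

\noindent{\bf Step 5.} {\it Conclusion.}

By (\ref{eq_upper_complex}) and (\ref{eq_lower}), fact (P3) applies on $U\times\C$. Along a subsequence we obtain
a plurisubharmonic function $v\not\equiv-\infty$ with $v(z,t)\le|t|$. It equals $\limsup v_m$ outside a set
$\{\psi=-\infty\}$, where $\psi\not\equiv-\infty$ is plurisubharmonic on $\C^{n+1}$.

The points $z$ with $\psi(z,\cdot)\equiv-\infty$ form a pluripolar set in $\C^n$. Let $S$ be its complement in
$U\cap B^{\rm o}$; this set is not pluripolar. For $x\in S$, (\ref{eq_upper_real}) gives $v(x,t)\le\Re(tf(x))$
for almost every $t$, and hence for every $t$ by the sub-mean value inequality. Lemma \ref{lem_liouville} now
provides $\hat f\in\Oc(U)$, with $|\hat f|\le1$, which equals $f$ on $U\cap B^{\rm o}$ outside a pluripolar set.
By (P1) the equality holds on a dense subset of $U\cap B^{\rm o}$, and by continuity it holds on all of
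$U\cap B^{\rm o}$.
\end{proof}

\section{Proof of the Main Theorem}

Let $f\in\Os(\Gamma)$. We may assume that $\|f\|_\Gamma=1$.

We shall glue local extensions by means of the following remark. If two convex open subsets of $\C^n$ are
invariant under conjugation and meet, then their intersection is connected and contains a nonempty open subset of
$\R^n$. So holomorphic functions on these sets which agree at their common real points agree on the intersection.

\smallskip
\noindent{\bf Step 1.} {\it Proof of Part 2).}

Let $a\in\Omega$, $10<R<d(a)$ and $0<\rho<1$ be such that
$$\theta:=\rho(1-\eta\sqrt n)-100\sqrt n/R^2>0 .$$
Put $B:=\B(a,R)$, $\kappa:=8/R^2$ and
$$U:=\{x+iy:\ |x-a|<1,\ \|y\|_1<\theta\}.$$
By Lemma \ref{lem_continuous}, the $2n$ mappings
$$H_{j,\pm}(x,s):=\big(\gamma_j(x,\pm i\rho s),\,F_j(x,\pm i\rho s)\big),\qquad(x,s)\in B\times[0,1],$$
are deformations of the graph of $f|_B$. By Proposition \ref{prop_pluripolar} the union of their images is
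pluripolar.

Let us check (\ref{eq_rim}). Given a unit vector $\omega$, choose $j$ with $|\omega_j|$ maximal, so that
$|\omega_j|\ge1/\sqrt n$, and take the sign $\pm$ opposite to that of $\omega_j$. Let $z\in U$ and
$w:=z-\gamma_j(x,\pm i\rho s)$. Then $|\Im w|\le3$. If $s=1$, then (\ref{eq_eta}) gives
$$-\omega\cdot\Im w\le|\omega_j|\theta-\rho|\omega_j|+\rho\eta
\le|\omega_j|\big(\theta-\rho(1-\eta\sqrt n)\big)\le-\frac{100}{R^2},$$
and so $\varphi_\omega(w)\le-100/R^2+9\kappa=-28/R^2$ by (\ref{eq_phi}). If $x\in\partial B$, then
$|\Re w|\ge R-3\ge0.7R$, and so
$$\varphi_\omega(w)\le3+9\kappa-0.49\,\kappa R^2\le3+0.72-3.92=-0.2 .$$

Theorem \ref{thm_deformation} therefore gives a holomorphic function on $U$, bounded by $1$ and equal to $f$ on
$U\cap\R^n$. As $a$, $R$ and $\rho$ vary, the sets $U$ cover $\widehat W$, and the extensions glue by the above
remark. The extension is unique because every component of $\widehat W$ meets $\R^n$.

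\smallskip
\noindent{\bf Step 2.} {\it Proof of Part 1).}

Fix $a\in\Omega$. After a real affine change of coordinates, $a=0$ and $\partial_t\gamma_j(0,0)=e_j$ for all
$j$. For small $r>0$ put
$$\gamma^r_j(x,t):=r^{-1}\gamma_j(rx,rt),\qquad|x|<20n,\quad t\in E .$$
The derivatives $\partial_t\gamma_j$ are continuous, by Cauchy's formula. Hence, for an $r$ depending only on
$\Gamma$ and $a$, the fields $\gamma_j^r$ form an $\eta$-cross $\Gamma^r$ over $\{|x|<20n\}$ with
$\eta=1/(2\sqrt n)$. The function $x\mapsto f(rx)$ belongs to $\Os(\Gamma^r)$ and has norm at most $1$, and the
set $\widehat W$ of $\Gamma^r$ contains $0$.

By Part 2), $f$ extends holomorphically, with bound $1$, to a complex ball centered at $a$ whose radius depends
only on $\Gamma$ and $a$. Let $\widehat\Omega$ be the union of these balls. The extensions glue as before, and
the Main Theorem is proved. \hfill$\square$

\section{Applications}

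Let $\Fc$ be a continuous foliation with $k$-dimensional leaves on a real analytic $n$-manifold $X$. We say that
$\Fc$ has {\it uniformly analytic leaves} if, in analytic local coordinates, every point lies in the image of a
foliation chart
$$\Psi:A\times(-1,1)^k\longrightarrow\R^n,\qquad A\subset\R^{n-k}\ \text{open},$$
of the following kind: $\Psi$ is a homeomorphism onto an open set, and the plaques $\Psi(a,\cdot)$ are immersions
which extend holomorphically to $E^k$ with a bound independent of $a$. A function $f$ is {\it uniformly analytic
along} $\Fc$ if the charts can be chosen so that the functions $f\circ\Psi(a,\cdot)$ also extend holomorphically
to $E^k$ with a bound independent of $a$.

Our first application is the analytic Journ\'e lemma, for any number of foliations.

\begin{theorem}\label{thm_journe}
Let $\Fc_1,\dots,\Fc_p$ be continuous foliations of $X$ with uniformly analytic leaves, whose tangent spaces span
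$T_xX$ at every point $x$. If $f:X\to\C$ is uniformly analytic along each of them, then $f$ is real analytic.
\end{theorem}

\begin{proof}
Fix a point, and for each foliation take a chart $\Psi$ around it as above. By Vitali's theorem the extension of
$\Psi$ is continuous on $A\times E^k$. Write $\Psi^{-1}(x)=(a(x),y(x))$. For small $r>0$ the mappings
$$(x,t)\longmapsto\Psi\big(a(x),y(x)+rte_i\big),\qquad i=1,\dots,k,$$
are fields of arcs near the given point, and $f$ has uniformly bounded holomorphic extensions along them. Among
the fields so obtained from $\Fc_1,\dots,\Fc_p$ there are $n$ whose tangent vectors are independent at the point,
and hence near it. Part 1) of the Main Theorem applies to these.
\end{proof}

The same definition makes sense for a foliation of a $\mathcal C^1$ submanifold $Y\subset\R^q$, the charts $\Psi$
being regarded as mappings into $\R^q$.

\begin{corollary}
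If a $\mathcal C^1$ submanifold $Y\subset\R^q$ carries finitely many continuous foliations with uniformly
analytic leaves whose tangent spaces span $TY$, then $Y$ is real analytic.
\end{corollary}

\begin{proof}
Locally $Y$ is the graph of a mapping $f$ over one of its tangent spaces. The linear projection onto this space
carries the foliations to foliations as in Theorem \ref{thm_journe}, and the components of $f$ are uniformly
analytic along them.
\end{proof}

Our second application assumes no uniformity of the function at all.

\begin{theorem}\label{thm_generic}
Let $\Fc_1,\Fc_2$ be transverse continuous foliations of $X$ with uniformly analytic leaves. If the restriction
of $f:X\to\C$ to every leaf of $\Fc_1$ and of $\Fc_2$ is real analytic, then $f$ is real analytic on a dense open
subset of $X$.
\end{theorem}

\begin{proof}
Let $V\subset X$ be nonempty and open, and let $\Psi$ be a chart of $\Fc_1$ with image in $V$. For $l\ge1$ let
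$A_l$ be the set of $a\in A$ such that $f\circ\Psi(a,\cdot)$ extends from $(-1/l,1/l)^k$ to a holomorphic
function on $l^{-1}E^k$ bounded by $l$. These sets cover $A$.

Each $A_l$ is closed in $A$. Indeed, let $A_l\ni a_i\to a\in A$. Along a subsequence the extensions converge
locally uniformly to a holomorphic function $h$ bounded by $l$. Fix $y\in(-1/l,1/l)^k$. The plaques
$\Psi(a_i,\cdot)$ converge to $\Psi(a,\cdot)$ locally in $\mathcal C^1$. By transversality they meet the
$\Fc_2$-plaque through $\Psi(a,y)$ at points $\Psi(a_i,y_i)$ with $y_i\to y$. Since $f$ is continuous on that
plaque, $h(y)=f(\Psi(a,y))$. Thus $a\in A_l$.

By Baire's theorem some $A_l$ has an interior point. So $f$ is uniformly analytic along $\Fc_1$ on a nonempty
open set $V'\subset V$. Repeating the argument in $V'$ for $\Fc_2$, we find a nonempty open subset of $V$ on
which Theorem \ref{thm_journe} applies.
\end{proof}

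We close with three examples which mark the limits of these results.

\begin{example}[The tube is optimal]\label{ex_sharp}
Let $\Omega=\R^n$, $\varepsilon\in\{-1,1\}^n$ and $\beta:=1-\eta\sqrt n$. The fields
$$\gamma_j(x,t):=x+t\big(e_j-\eta\,\varepsilon_j\,\varepsilon/\sqrt n\big)$$
satisfy (\ref{eq_eta}), and $\varepsilon\cdot\gamma_j(x,t)=\varepsilon\cdot x+\varepsilon_j\beta t$. Let $h$ be a
bounded holomorphic function on the strip $\{|\Im s|<\beta\}$ which continues across no boundary point. Then
$f(x):=h(\varepsilon\cdot x)$ belongs to $\Os(\Gamma)$, and its extension continues across no point where
$\varepsilon\cdot\Im z=\beta$. Every boundary point of the tube $\widehat W$ is of this form for some
$\varepsilon$. If $\eta=1/\sqrt n$, then every function of $\varepsilon\cdot x$ is constant along all the arcs.
\end{example}

\begin{example}[The fields must be continuous]\label{ex_discontinuous}
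Let $\Omega:=(-1,1)^2$ and let $0<\eta<1/\sqrt2$ be arbitrarily small. Choose positive integers $N_k$ with
$\sum_{k\ge1}\pi\,10^k4^{k^2}/N_k\le\eta$, and put
$$f(x,y):=\sum_{k\ge1}e^{-N_k^2}\,\frac{\sin(N_kx)}{y^2+4^{-k}} .$$
This function is $\mathcal C^\infty$. It has uniformly bounded holomorphic extensions along the horizontal arcs
$t\mapsto(x_0+t,y_0)$, $(x_0,y_0)\in\Omega$. To obtain a second arc through $(x_0,y_0)$, put
$$\phi(y):=x_0+\sum_{k\ge1}b_k\,(y^2-y_0^2)\prod_{1\le l<k}(y^2+4^{-l}).$$
At $y=\pm i2^{-k}$ all the terms are real when the $b_l$ are, those of index greater than $k$ vanish, and the
coefficient of $b_k$ has modulus at least $4^{-k^2}$. We can therefore choose real numbers $b_k$ recursively,
with $|b_k|\le\pi4^{k^2}/N_k$, so that $N_k\phi(\pm i2^{-k})\in\pi\mathbb Z$ for all $k$.

Then $\phi(y_0)=x_0$, and $|\phi-x_0|\le\eta$ for $|y|\le3$. In the $k$-th term of $f(\phi(y),y)$ the poles
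cancel. By the maximum principle this term is at most $e^{N_k-N_k^2}$ for $|y|\le2$. So $f$ also has uniformly
bounded holomorphic extensions along the arcs $t\mapsto(\phi(y_0+t),y_0+t)$, which satisfy (\ref{eq_eta}).

Thus every hypothesis of the Main Theorem holds, except that the second arc does not depend continuously on
$(x_0,y_0)$. But $f$ is analytic at no point of the line $y=0$. Indeed, if $x/\pi$ is irrational, then
$f(x,\cdot)$ is meromorphic on $\C\setminus\{0\}$ with poles at all the points $\pm i2^{-k}$.
\end{example}

\begin{example}[Uniformity is needed along both foliations]
A continuous function on a rectangle which is analytic in $x$ and uniformly analytic in $y$ is real analytic (see
\cite{BZ}). This fails for continuous foliations. The mapping $\Psi(a,y):=(a^3+ay^2,y)$ is a homeomorphism of
$\R^2$. It defines a foliation with uniformly analytic leaves, transverse to the horizontal lines. Write
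$\Psi^{-1}(x,y)=(a(x,y),y)$ and put $f(x,y):=y\,a(x,y)$. This continuous function is uniformly analytic along
the foliation and analytic on every horizontal line. If it were analytic at the origin, then so would be
$a=f/y$, whereas $a(x,0)=x^{1/3}$. In particular, the dense open set in Theorem \ref{thm_generic} need not be all
of $X$.
\end{example}

\end{document}
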